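# Freeze Tag with Teams: a Constant-Factor Approximation in Trees, Planar and Minor-Free Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Freeze Tag Problem asks for the fastest way to wake up $n$ sleeping robots, starting from a single awake one. In edge-weighted graphs, the best published polynomial-time approximation ratio is $O(\sqrt{\log n})$, and no better ratio is published for weighted trees. We give a deterministic polynomial-time constant-factor approximation for every class of graphs that excludes a fixed minor. Edge lengths and the number of robots per vertex are arbitrary. The result covers trees, planar graphs and polygonal domains with holes, and it extends to degree-bounded minimum-diameter spanning trees in these metrics. The algorithm resembles the team strategy recently introduced for distributed Freeze Tag: teams recruit inside disjoint regions and travel between regions through small separators.

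## 1 Introduction

In the Freeze Tag Problem (FTP), an awake robot wakes up a sleeping one by moving to it. From then on both can work. The goal is to minimize the *makespan*, the time at which the last robot wakes up.

In the open plane, constant ratios are easy to obtain, because a dense swarm contains many close pairs. Obstacles and road networks destroy this property. A team may then have to choose between a small group nearby and a large group far away, and such choices arise at every scale. Arkin *et al.* [ABFMS06], who introduced the problem, left its approximability open even on trees. We show that a constant ratio is achievable on trees and on every minor-closed class other than the class of all graphs.

### 1.1 State of the art

**Freeze Tag.** FTP is NP-hard on weighted stars, and NP-hard to approximate within a factor smaller than $5/3$ in general graphs [ABFMS06]. Constant ratios are known for stars and for $\ell_p$ spaces of fixed dimension [ABFMS06], and for unweighted graphs with exactly one robot on every vertex [ABGHM03].

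For general metrics, Könemann, Levin and Sinha [KLS05] obtain $O(\sqrt{\log n})$, as a case of their algorithm for degree-bounded minimum-diameter spanning trees. The overview in [ABFMS06] lists this same ratio for trees, and $2^{O(\sqrt{\log\log n})}$ for ultrametrics. Approximation algorithms for robots inside a polygon are proposed in [RBM24]. Other recent work bounds the worst-case makespan in normed planes [BCGH24] or requires the robots to return home [BGH+26].

**Distributed Freeze Tag.** Gavoille, Hanusse, Le Bouder and Marcé [GHLM25] consider robots in the plane that have limited visibility. Their algorithms rest on the following idea.

- The plane is cut into disjoint regions, so that wake-up trees built in different regions never compete for a robot.
- A team entering a region recruits there the robots needed for the next regions.
- Thin separators control what connects a region to the outside.

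Their wave algorithm nests this construction, by running their separator algorithm inside each cell of a coarser grid.

Our architecture resembles theirs, and we take the notion of recruiting teams from them, but none of their theorems. In their setting one fixed team size suffices, because the goal is a worst-case bound. We must compete with the optimum of each instance, so the sizes and routes of the teams have to be computed.

**Decompositions.** We use the partitions of Klein, Plotkin and Rao [KPR93, FT03] and the extension of Baker's layering [Bak94] to minor-free graphs [DDO+04, DHK05]. Keeping rounded counters in a dynamic program over a shallow decomposition is an idea found in Lampis [Lam14]. The reduction to wake-up trees with few edges per path is a variant of the pseudo-balanced trees of [ABFMS06].

### 1.2 The Model

**Computational Model.** The input is a connected graph $G_0$ with nonnegative rational edge lengths, an awake robot at a vertex $s$, and a list of $n$ sleeping robots with their vertices. A vertex may hold any number of robots, including none. Robots move at unit speed, and the schedule is computed centrally. We set $N=|V(G_0)|+n$ and $\lambda=\lceil\log_2(n+1)\rceil$.

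We fix $r\ge4$ and assume that $G_0$ has no $K_r$ minor. All hidden constants, including exponents of running times, may depend on $r$.

**Wake-up forests.** We identify a sleeping robot with its position. The length of a pair of robots is their distance in the graph.

**Definition 1.** A *$(k,D)$-forest* on a set $X$ of robots is a family of at most $k$ disjoint rooted trees with nodes in $X$. Every node has at most two children, and every path from a root has length at most $D$. We write $\mu(X,k,D)$ for the largest number of nodes of such a forest.

A robot standing at the root of one of these trees wakes up the whole tree in time $D$. Conversely, suppose that $k$ robots start from positions of their choice and, within time $D$, only robots of $X$ are awakened. The awakened robots then form a $(k,D)$-forest: the children of $v$ are the next robot awakened by $v$ and the next robot awakened by the robot that woke $v$.

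**Problem Definition.** A *wake-up tree* is a rooted tree spanning all the robots, in which the root $s$ has one child and every other node has at most two. Its *depth* is the largest length of a path from $s$. The optimal makespan $\mathrm{OPT}$ is the least depth of a wake-up tree.

### 1.3 Contributions

**Theorem 1.** *For every $r$, there is a deterministic polynomial-time algorithm that, given an instance of FTP in a $K_r$-minor-free graph, returns a wake-up tree of depth $O(\mathrm{OPT})$.*

Table 1 compares this with earlier bounds. The theorem does not cover arbitrary metrics.

| Setting | Previous ratio | This paper |
|---|---|---|
| Ultrametrics | $2^{O(\sqrt{\log\log n})}$ [ABFMS06] | $O(1)$, Th. 1 |
| Weighted trees | $O(\sqrt{\log n})$ [KLS05] | $O(1)$, Th. 1 |
| Planar and minor-free graphs | $O(\sqrt{\log n})$ [KLS05] | $O(1)$, Th. 1 |
| Minimum diameter with degree $\Delta$, minor-free metrics | $O(\sqrt{\log_\Delta n})$ [KLS05] | $O(1)$, Cor. 2 |

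*Table 1: Polynomial-time approximation ratios.*

Two difficulties shape the algorithm.

First, each level of nested regions costs a constant factor in time, so we can afford only a constant number of levels. We use three. Each schedules about $(\log n)^{1/3}$ rounds of team moves at once, which is few enough for a dynamic program over separators to be polynomial.

Second, a region may be visited again after some of its robots have left. Losing a constant fraction of the recruits at each visit would compound over the rounds. We avoid this loss by keeping a reserve in every region.

**Roadmap.** Section 2 states the building blocks. Section 3 describes the algorithm $\mathcal A_{\mathrm{team}}$, and Section 4 gives two consequences. Section 5 lists open questions. The deferred proofs are in Sections 6 and 7.

## 2 Building Blocks

### 2.1 Normal form

We first reduce the range of relevant distances to $O(\log n)$.

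**Lemma 1 (Normal form).** *Given $t>0$ with $t\ge\mathrm{OPT}$, one can build in polynomial time an integer $\ell\le N$ and an instance with the same robots in an unweighted $K_r$-minor-free graph $G$, such that:*

1. *any two sleeping robots are at distance more than $\ell$ in $G$;*
2. *some wake-up tree has depth at most $19\lambda\ell$ in $G$;*
3. *a wake-up tree of depth $D$ in $G$ has depth at most $Dt/(\lambda\ell)$ in $G_0$.*

From now on, distances and diameters are measured in $G$.

### 2.2 Regions

An edge is *cut* by a partition if its ends lie in different parts.

**Lemma 2 (Regions).** *There are integers $\rho,\beta\ge2$, depending only on $r$, with the following property. For every integer $\delta\ge1$, one can list $\delta^\rho$ partitions of $V(G)$, in time polynomial in $|V(G)|$ and $\delta$, such that:*

1. *every part is connected and has diameter at most $\beta\delta$;*
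2. *every edge is cut by at most a fraction $\rho/\delta$ of the listed partitions.*

We call the parts *regions*. Contracting them gives the *region graph*. It is a minor of $G$, so it is $K_r$-minor-free.

### 2.3 Separators

Give every vertex of a graph a loop. A *separator tree* of the graph is a rooted binary tree whose leaves are its edges and loops. The *boundary* of a node consists of the vertices incident both to a leaf below this node and to a leaf elsewhere. The *width* is the largest size of a boundary.

**Lemma 3 (Separators).** *Given a $K_r$-minor-free graph with $N^{O(1)}$ vertices and an integer $\kappa\ge2$, one can split its vertices into $\kappa$ classes in polynomial time. After deleting any one class, a separator tree of width $O(\kappa)$ and height $O(\log N)$ can be computed in time $2^{O(\kappa)}N^{O(1)}$.*

### 2.4 Recruitment with a reserve

In the next lemma, $m$ robots of a region have already been sent away, and a visiting team of $g$ robots wants $y$ more. The given forest was computed for the untouched region, so it may rely on robots that have left.

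**Lemma 4 (Recruitment).** *Let $C$ be a set of vertices of diameter at most $\beta\delta$, and let $Y$ be a set of robots initially in $C$. Let $m+y\le|Y|$. Assume that:*

- *exactly $a$ robots of $Y$ are awake, where $a\ge\min\{|Y|,2m\}$;*
- *$a-m$ of them, and $g$ further awake robots, stand in $C$;*
- *a $(2g,c\delta)$-forest on $Y$ with at least $y$ nodes is given.*

*Then in time $(4c+8\beta)\delta$ these robots can raise the number of awakened robots of $Y$ to at least $\min\{|Y|,2(m+y)\}$. No robot outside $Y$ is awakened, and all participants end in $C$.*

## 3 The team algorithm

Set
$$H=\lceil(19\lambda)^{1/3}\rceil,\qquad D_j=\ell H^j\quad(0\le j\le3),$$
$$T=(2\rho+1)H,\qquad \kappa=4\rho H+2,\qquad \theta=\frac1{8T}.$$

The procedure $\mathcal A_{\mathrm{team}}(j,X,k)$ receives a set $X$ of robots of diameter at most $\beta D_j$ and a team size $k$. It may take a constant factor longer than $D_j$, but it must wake up at least $\mu(X,k,D_j)$ robots. This exact count is what allows the procedure to be used repeatedly by the level above.

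Let $j\ge1$ and $\delta=D_{j-1}$. Fix a partition from Lemma 2 and a subgraph $\Gamma$ of its region graph. Write $X_C$ for the robots of $X$ in region $C$. Let $F(C,g)$ be the forest returned by $\mathcal A_{\mathrm{team}}(j-1,X_C,g)$, and $|F(C,g)|$ its number of nodes.

**Definition 2.** A *plan* on $\Gamma$ consists of the following nonnegative integers:

- $s_C$, the number of robots that start in region $C$;
- $x^i_{C,C'}$ for $0\le i<T$, the number that go from $C$ to $C'$ after round $i$, where $C'$ is $C$ or a neighbour of $C$ in $\Gamma$;
- $y_{C,i}$ for $0\le i\le T$, the number recruited in $C$ in round $i$.

Put $\mathrm{in}_{C,0}=s_C$ and $\mathrm{out}_{C,T}=0$. For $0\le i<T$, put $\mathrm{in}_{C,i+1}=\sum_{C'}x^i_{C',C}$ and $\mathrm{out}_{C,i}=\sum_{C'}x^i_{C,C'}$. We require, for all $C$ and $i$:

- **(P1)** $\sum_C s_C\le k$;
- **(P2)** $\mathrm{out}_{C,i}\le \mathrm{in}_{C,i}+y_{C,i}$;
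- **(P3)** $\sum_i y_{C,i}\le|X_C|$;
- **(P4)** $y_{C,i}\le|F(C,g)|$ for some $g\le2\,\mathrm{in}_{C,i}$.

The *value* of the plan is $\sum_{C,i}y_{C,i}$. The plan is *slack* if it also satisfies:

- **(S1)** $y_{C,i}\le\mu(X_C,\mathrm{in}_{C,i},\delta)$;
- **(S2)** $\mathrm{out}_{C,i}\le(1-\theta)(\mathrm{in}_{C,i}+y_{C,i})$ whenever $\mathrm{in}_{C,i}+y_{C,i}\ge1/\theta$.

Slack plans appear only in the analysis. Their margin absorbs the rounding errors of the dynamic program.

> **$\mathcal A_{\mathrm{team}}(j,X,k)$**
>
> 1. **Termination.** If $j=0$, $k=0$ or $k\ge|X|$, return $\min\{k,|X|\}$ robots of $X$ as one-node trees.
> 2. **Partition.** For each partition listed by Lemma 2 with $\delta=D_{j-1}$:
>    - **(i) Survey.** Compute $F(C,g)$ recursively for every region $C$ and every $g\le8n$.
>    - **(ii) Separation.** Split the region graph into $\kappa$ classes by Lemma 3.
>    - **(iii) Planning.** For each class, delete it and compute a plan on the remaining graph $\Gamma$ by Lemma 6.
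> 3. **Recruitment.** Carry out a plan of largest value among those found, by Lemma 7.
> 4. **Sweep.** Every awakened robot of $X$ returns to its initial position. It then wakes up seven more robots of $X$, as long as any are left.
> 5. Return the forest of this schedule.

*Figure 1: Description of $\mathcal A_{\mathrm{team}}$.*

Define $c_0=0$ and $c_j=(4\rho+4)(4c_{j-1}+10\beta)+7\beta$.

**Theorem 2.** *Let $0\le j\le3$, and let $X$ have diameter at most $\beta D_j$. Then $\mathcal A_{\mathrm{team}}(j,X,k)$ returns in polynomial time a $(k,c_jD_j)$-forest on $X$ with at least $\mu(X,k,D_j)$ nodes.*

The proof, in Section 7, has three steps. Some slack plan retains an eighth of the best forest (Lemma 5). We can compute a plan that is at least as good (Lemma 6). Every plan can be carried out in time $O(D_j)$ (Lemma 7).

**Proof of Theorem 1.** Let $R$ be the largest distance in $G_0$ from $s$ to a robot. We may assume $R>0$. The number of awake robots can be doubled every $2R$ time units, so $R\le\mathrm{OPT}\le2\lambda R$. We try $t=2^iR$ for $0\le i\le\lceil\log_2(2\lambda)\rceil$ and keep the best wake-up tree found. One of these values satisfies $\mathrm{OPT}\le t\le2\,\mathrm{OPT}$.

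For this $t$, apply Lemma 1 and let $X$ be the set of all sleeping robots. We have $19\lambda\ell\le D_3\le152\lambda\ell$. Hence $\mu(X,1,D_3)=n$, every robot is within $D_3$ of $s$, and $X$ has diameter at most $2D_3\le\beta D_3$.

By Theorem 2, $\mathcal A_{\mathrm{team}}(3,X,1)$ returns a single tree that spans $X$. Joining $s$ to its root gives a wake-up tree of depth at most $(c_3+1)D_3$ in $G$. In $G_0$ its depth is at most $152(c_3+1)t\le304(c_3+1)\,\mathrm{OPT}$. ∎

## 4 Obstacles and degree bounds

**Corollary 1.** *FTP has a polynomial-time constant-factor approximation for the geodesic distance in a polygonal domain with any number of holes.*

*Proof.* Consider the initial positions of the robots and the corners of the domain. Draw every segment between two such points that lies in the domain, and put a vertex at every crossing. This gives a planar graph of polynomial size. It lies in the domain and contains a geodesic between any two robots. Replace each edge length by a rational upper bound within a factor $2$, and apply Theorem 1. ∎

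**Corollary 2.** *Let $P$ be a set of vertices of a $K_r$-minor-free weighted graph, with the induced metric, and let $\Delta\ge3$. In polynomial time one can find a tree on $P$ of maximum degree at most $\Delta$ whose diameter is within a constant factor of the least possible. The factor does not depend on $\Delta$.*

*Proof.* We may assume $\Delta\le|P|$. For each $p\in P$, consider the instance with its source at $p$ and $\Delta-2$ sleeping robots at every other point of $P$. If $p$ is a leaf of an optimal tree, that tree yields a schedule whose makespan is at most its diameter.

Conversely, take a schedule of makespan $D$. Say that a robot *opens* $v\in P\setminus\{p\}$ if it performs the first wake-up at $v$. Let the parent of $v$ be the previous point opened by that robot, or its initial point if there is none. Then $v$ has at most $\Delta-1$ children: one from the robot that opened it, and one from each robot initially there. The point $p$ has at most one child. The resulting tree has depth at most $D$, hence diameter at most $2D$. Apply Theorem 1 for every $p$ and keep the best tree. ∎

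## 5 Discussion

We did not optimize the ratio or the running time, and both are large. The algorithm is centralized and needs the positions of all robots.

The excluded minor is used only in Lemmas 2 and 3. Both fail in general graphs, for instance in expanders. We therefore do not settle whether arbitrary metrics admit a polynomial-time constant-factor approximation.

The $5/3$ hardness bound is for general graphs. Does FTP admit a polynomial-time approximation scheme on trees, or on planar graphs? Our method loses a constant factor because every change of region is charged the diameter of a region.

## 6 Building blocks - details

### 6.1 Normal form

**Proof of Lemma 1.** Let $\sigma=t/\lambda$. We first show that $G_0$ has a wake-up tree of depth at most $10t$ in which every path from $s$ has at most $3\lambda$ edges.

Take an optimal wake-up tree, and let $a(v)\le t$ be the depth of robot $v$. A *block* is a maximal connected set of sleeping robots of this tree with the same value of $\lfloor a(v)/\sigma\rfloor$. Each robot is within $\sigma$ of the top robot of its block, and a path from $s$ meets at most $\lambda+1$ blocks.

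A block $Q$ has at most $|Q|+1$ child blocks. Let $W(Q)$ be one plus the number of robots in $Q$ and below it. Create $|Q|+1$ *slots*: one of weight $W(Q')$ for each child block $Q'$, and spare slots of weight $1$. These weights sum to $W(Q)$.

By Kraft's inequality, there is a binary tree whose leaves are the slots, in which a slot of weight $w$ has depth at most $\lceil\log_2(W(Q)/w)\rceil$. Suppress its nodes with one child. It then has exactly $|Q|$ internal nodes, which we fill with the robots of $Q$ in any order. Plug the tree of each child block into its slot, and attach the tree of the top block to $s$.

Every robot lies on a path from $s$ to a spare slot. Along this path the logarithms telescope, so it contains at most $\log_2(n+1)+\lambda+1\le3\lambda$ robots. An edge inside a block has length at most $2\sigma$. An edge entering a block is at most $3\sigma$ longer than the original edge entering that block, and these original edges lie on one path of the optimal tree. The new depth is thus at most $t+9\lambda\sigma=10t$.

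We now build $G$. Let $\ell=|V(G_0)|$ and $u=\sigma/\ell$.

- Delete the edges longer than $2t$, and keep the component of $s$. No distance between robots changes, since all robots are within $t$ of $s$.
- Replace each edge of length $z$ by a path of $\lfloor z/u\rfloor+1$ unit edges.
- Move each sleeping robot to the end of a new pendant path of $\ell$ edges.

The graph has polynomial size. Since $r\ge4$, no $K_r$ minor is created. Sleeping robots are now at distance at least $2\ell$ from each other, which gives item 1.

The distances $d_0$ in $G_0$ and $d$ in $G$ between two robots satisfy
$$d_0\le u\,d\le d_0+3\sigma.$$
As $u=t/(\lambda\ell)$, the left inequality gives item 3. By the right one, the tree built above has depth at most $(10t+9\lambda\sigma)/u=19\lambda\ell$ in $G$, which gives item 2. ∎

### 6.2 Regions

A *chop* with offset $o\in\{0,\dots,\delta-1\}$ acts on every connected component of a graph. It runs a breadth-first search in the component and deletes the edges between levels $i$ and $i+1$, for all $i\equiv o\pmod\delta$. We use the following theorem of Klein, Plotkin and Rao [KPR93]; see also [FT03].

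> There are $\rho$ and $\beta$, depending only on $r$, such that the following holds for every unweighted $K_r$-minor-free graph $G$. After $\rho$ successive chops with arbitrary offsets, any two vertices of one component are at distance at most $\beta\delta$ in $G$.

**Proof of Lemma 2.** Fix a rule for choosing the roots of the searches. List the final components for each of the $\delta^\rho$ sequences of offsets. Given the earlier offsets, a chop deletes a given edge for at most one of its $\delta$ offsets. A union bound over the $\rho$ chops gives item 2. ∎

### 6.3 Separators

We use three known results.

- **[DHK05]**, building on [DDO+04]. For $\kappa\ge2$, the vertices of a $K_r$-minor-free graph can be split in polynomial time into $\kappa$ classes, so that deleting any one class leaves treewidth $O(\kappa)$. For planar graphs the classes are the breadth-first levels modulo $\kappa$ [Bak94].
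- **[RS95]**. For a graph of treewidth $w$, a tree decomposition of width $O(w)$ can be found in time $2^{O(w)}$ times a polynomial.
- **[BH98]**. A tree decomposition of width $w$ can be turned in polynomial time into a binary one of width at most $3w+2$ and logarithmic height.

**Proof of Lemma 3.** After deleting a class, these results give a rooted binary tree decomposition of width $O(\kappa)$ and height $O(\log N)$. Assign every edge and loop to one bag that contains its ends.

Proceed from the leaves up. For each bag, build a balanced binary tree on the edges and loops assigned to it. Join this tree to the trees of the child bags, using at most two new nodes and omitting empty trees. The total height is $O(\log N)$.

The bags that contain a given vertex form a connected subtree. Hence the boundary of a node created for a bag is contained in that bag. ∎

### 6.4 Recruitment

**Proof of Lemma 4.** If $a=|Y|$, there is nothing to do. Otherwise $a\ge2m$, so at least $g+a/2$ awake robots stand in $C$.

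Delete from the forest all robots that are already awake. Each deletion adds at most two trees, so at most $2g+2a\le4(g+a/2)$ trees remain. Each has depth at most $c\delta$. Assign at most four trees to each awake robot in $C$. It goes to their roots in turn and wakes up each tree, which takes time at most $4(\beta+c)\delta$ in all.

Now $a'\ge\max\{a,y\}$ robots of $Y$ are awake, and $a'-m\ge a'/2$ of them stand in $C$. Each of these wakes up four more robots of $Y$, as long as any are left. This takes time at most $4\beta\delta$. The number of awakened robots of $Y$ is then at least $\min\{|Y|,3a'\}$. Finally $3a'\ge2m+2y$, because $2m\le a\le a'$ and $y\le a'$. ∎

## 7 Proofs of $\mathcal A_{\mathrm{team}}$

We prove Theorem 2 by induction on $j$. The cases of Step 1 are immediate. In particular, by Lemma 1, a forest of depth at most $D_0=\ell$ has no edge.

Fix $j\ge1$ and $1\le k<|X|$. Write $D=D_j$, $\delta=D_{j-1}$, $c=c_{j-1}$ and $M=\mu(X,k,D)$. Each set $X_C$ has diameter at most $\beta\delta$. By induction, $F(C,g)$ is a $(g,c\delta)$-forest with
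$$|F(C,g)|\ge\mu(X_C,g,\delta).\tag{1}$$
In particular (S1) implies (P4).

### 7.1 Existence of a plan

**Lemma 5.** *One of the graphs $\Gamma$ considered in Step 2 has a slack plan of value at least $M/8$.*

*Proof.* Take a $(k,D)$-forest on $X$ with $M$ nodes, and fix a shortest path of $G$ for each of its edges. For a node $v$, concatenating these paths gives a walk $P_v$ from the root of its tree to $v$. Let $a(v)\le D$ be its length.

**Choice of $\Gamma$.** Given a partition, let $\chi(v)$ be the number of cut edges along $P_v$, counted with multiplicity. Over the listed partitions, $\chi(v)$ has average at most $\rho D/\delta=\rho H$. By Markov's inequality, some partition has $\chi(v)\le2\rho H$ for at least $M/2$ nodes. Fix this partition.

For each such node, $P_v$ meets at most $2\rho H+1=\kappa/2$ regions, hence at most half of the classes. So some class is avoided by $P_v$ for at least $M/4$ of these nodes. Let $\Gamma$ be the region graph without this class.

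Keep the nodes $v$ such that $\chi(v)\le2\rho H$ and $P_v$ avoids this class. This set is closed under taking ancestors, so it forms a subforest with at least $M/4$ nodes.

**Pieces.** Give each kept node the round
$$\varphi(v)=\chi(v)+\lfloor a(v)/\delta\rfloor\le T.$$
Both terms are nondecreasing along the forest, and roots have round $0$. A *piece* is a maximal connected set of kept nodes with the same round. Both terms are constant on a piece. A piece therefore lies in one region and is a tree of depth less than $\delta$. A piece with $q$ nodes has at most $q+1$ child pieces.

Let $vv'$ be an edge from a piece to a child piece. Its path has at most $\varphi(v')-\varphi(v)$ cut edges. So one can go in $\Gamma$ from the region of $v$ to that of $v'$ in exactly $\varphi(v')-\varphi(v)$ steps, each following an edge or a loop.

**Tokens.** We form a forest of *tokens*, each with a region, a round and a weight. A piece gives one token, whose weight is its number of nodes. An edge between pieces gives a chain of tokens of weight $0$, one for each intermediate round of the walk above. A token of weight $q$ has at most $q+1$ children, all in the next round and in the same or a neighbouring region.

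Let $s_C$ count the root tokens in $C$. Let $x^i_{C,C'}$ count the tokens of round $i+1$ in $C'$ whose parent is in $C$. Let $y_{C,i}$ be the total weight of the tokens of round $i$ in $C$.

Then $\mathrm{in}_{C,i}$ is the number of tokens of round $i$ in $C$, and (P1) and (P2) hold. Pieces are disjoint trees of depth less than $\delta$, which gives (P3) and (S1). All these properties survive the deletion of a token together with its descendants.

**Margin.** Process $i=0,\dots,T-1$ in order. For a region $C$, put $Z=\mathrm{in}_{C,i}+y_{C,i}$. Suppose that $Z\ge1/\theta$ and $\mathrm{out}_{C,i}>(1-\theta)Z$. Among the children of the tokens of round $i$ in $C$, keep the $\lfloor(1-\theta)Z\rfloor$ whose subtrees are heaviest. Delete the others with their descendants.

We delete at most $\theta Z+1\le2\theta Z$ children out of more than $Z/2$. So we lose at most a fraction $4\theta$ of the weight of their subtrees. Subtrees rooted in the same round are disjoint, so each value of $i$ costs at most a fraction $4\theta$ of the total weight.

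Later deletions do not change $\mathrm{in}_{C,i}$, $y_{C,i}$ or $\mathrm{out}_{C,i}$. Hence (S2) holds at the end. The remaining weight is at least $(1-4\theta T)M/4=M/8$. ∎

### 7.2 Computation of a plan

**Lemma 6.** *For each graph $\Gamma$ of Step 2, one can compute in polynomial time a plan whose value is at least that of every slack plan on $\Gamma$.*

*Proof.* By Lemma 3, we can compute a separator tree of $\Gamma$ of width $O(H)$ and height $h=O(\log N)$. Let $b$ be the least integer with $2^b\ge8(h+1)/\theta$.

Call an integer *short* if it equals $p\,2^e$ with integers $0\le p<2^b$ and $e\ge0$. Integers below $2^b$ are short. Rounding an integer down or up to the nearest short integer multiplies it by a factor in $[1-\eta,1+\eta]$, where $\eta=2^{1-b}$. Since $\eta(h+1)\le\theta/4$,
$$(1-\eta)^{h+1}\ge1-\theta/2,\qquad(1+\eta)^{h+1}\le1+\theta/2.\tag{2}$$
There are $(\log N)^{O(1)}$ short integers in $[0,4n]$.

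**States.** A region is *closed* at the lowest node of the separator tree that has all its edges and its loop below it. A *state* of a node consists of:

- for every boundary region $C$ and every round $i$, two short integers $\mathrm{in}^-_{C,i}$ and $\mathrm{out}^+_{C,i}$, both at most $4n$, which estimate the contribution of the leaves below the node;
- the exact sum, at most $k$, of $s_C$ over the regions closed at or below the node.

For each state that can be reached, we store the largest total recruitment of those closed regions, together with a witness.

**Transitions.** At a leaf, we try all short values up to $4n$ for the at most $2T$ variables $x^i_{C,C'}$ of that edge or loop. At an inner node, we try all pairs of states of the children and add their counters. We round each $\mathrm{in}^-$ down and each $\mathrm{out}^+$ up to a short integer. States that exceed the bounds above are discarded.

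We then treat the regions closed at the node, one at a time. For such a region $C$, try every $s_C\le k$, and set $\mathrm{in}^-_{C,0}=s_C$ and $\mathrm{out}^+_{C,T}=0$. Choose integers $y_{C,i}$ of largest sum subject to
$$\max\{0,\mathrm{out}^+_{C,i}-\mathrm{in}^-_{C,i}\}\le y_{C,i}\le|F(C,2\,\mathrm{in}^-_{C,i})|,\qquad\sum_iy_{C,i}\le|X_C|.\tag{3}$$
This is done by starting from the lower bounds and increasing greedily. If (3) has no solution, this choice is discarded. The counters of $C$ are then dropped.

At the root all regions are closed, and we output the best witness. One exists, since the all-zero choice is never discarded.

**Soundness.** The variables of a witness satisfy $\mathrm{in}_{C,i}\ge\mathrm{in}^-_{C,i}$ and $\mathrm{out}_{C,i}\le\mathrm{out}^+_{C,i}$ when $C$ is closed. So (3) gives (P2), (P3) and (P4). The exact counter gives (P1).

**Completeness.** Take a slack plan. By (P1)–(P3), all its numbers $\mathrm{in}_{C,i}$ and $\mathrm{out}_{C,i}$ are at most $k+n\le2n$. Follow the computation that uses its values $s_C$, and its values $x^i_{C,C'}$ rounded down to short integers.

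Each contribution is rounded at most $h+1$ times. By (2), when $C$ is closed,
$$\mathrm{in}^-_{C,i}\ge(1-\theta/2)\,\mathrm{in}_{C,i},\qquad\mathrm{out}^+_{C,i}\le(1+\theta/2)\,\mathrm{out}_{C,i}.$$
For the same reason, no counter ever exceeds $4n$.

We check that the values $y_{C,i}$ of the slack plan satisfy (3). The bound on their sum is (P3). Since $2\,\mathrm{in}^-_{C,i}\ge\mathrm{in}_{C,i}$, the upper bound follows from (S1) and (1).

For the lower bound, put $Z=\mathrm{in}_{C,i}+y_{C,i}$. If $Z<2^b$, all terms and partial sums of $\mathrm{in}_{C,i}$ and $\mathrm{out}_{C,i}$ are short. The two estimates are then exact, and (P2) applies. Otherwise $Z\ge1/\theta$, and (S2) gives
$$\mathrm{out}^+_{C,i}\le(1+\theta/2)(1-\theta)Z\le(1-\theta/2)Z\le\mathrm{in}^-_{C,i}+y_{C,i}.$$

So this computation reaches the root with at least the value of the slack plan. The transitions depend only on the states, so storing one best witness per state loses nothing.

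**Running time.** A state has $O(HT)=O(H^2)$ rounded counters. The number of states of a node is therefore at most
$$(k+1)(\log N)^{O(H^2)}=(k+1)\,2^{O((\log N)^{2/3}\log\log N)},$$
which is polynomial in $N$. The transitions take time polynomial in $N$ and in this bound. ∎

### 7.3 Execution of a plan

**Lemma 7.** *Given a plan, $k$ robots starting from positions of their choice can wake up at least as many robots of $X$ as its value, and no others, in time $(2\rho+2)(4c+10\beta)D$.*

*Proof.* Place $s_C$ robots in each region $C$, and call them *travellers*. We run rounds $0,\dots,T$, each lasting $(4c+10\beta)\delta$.

Let $m_{C,i}=\sum_{i'<i}y_{C,i'}$. At the start of round $i$, we maintain the following for every region $C$ of $\Gamma$:

- $\mathrm{in}_{C,i}$ travellers stand in $C$;
- the number $a_C$ of awakened robots of $X_C$ is at least $\min\{|X_C|,2m_{C,i}\}$;
- exactly $m_{C,i}$ of these have been made travellers, and the other $a_C-m_{C,i}$ stand in $C$ as its *reserve*.

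This holds for $i=0$. In round $i$, apply Lemma 4 in every region, with $Y=X_C$, $g=\mathrm{in}_{C,i}$, $m=m_{C,i}$ and $y=y_{C,i}$. Its remaining hypotheses are given by (P3) and (P4). The sets $X_C$ are disjoint, so all regions work in parallel without conflict.

Afterwards $a_C\ge\min\{|X_C|,2(m+y)\}\ge m+y$. We can thus make travellers of $y$ robots of the reserve. By (P2), there are now enough travellers to send $x^i_{C,C'}$ of them to each $C'$. This move takes time at most $\beta\delta+1\le2\beta\delta$. Unused travellers stop and are ignored from then on. The invariant is restored.

At the end, $a_C\ge\sum_iy_{C,i}$ for every $C$. There are $T+1\le(2\rho+2)H$ rounds and $H\delta=D$, which gives the time bound. ∎

### 7.4 Proof of Theorem 2

By Lemmas 5 and 6, the plan chosen in Step 3 has value at least $M/8$. By Lemma 7, at least $M/8$ robots of $X$ are awake at time $\tau=(2\rho+2)(4c+10\beta)D$.

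In Step 4, returning home takes time at most $\tau$. The seven further wake-ups take time at most $7\beta D$, since $X$ has diameter at most $\beta D$. The number of awakened robots is multiplied by $8$ or reaches $|X|$, so it is at least $M$. The total time is at most $2\tau+7\beta D=c_jD$. The schedule therefore defines a $(k,c_jD_j)$-forest with at least $M$ nodes.

Finally, $\delta$ is polynomial in $N$. Each call thus examines polynomially many partitions and classes, does polynomial work for each, and makes polynomially many recursive calls. The recursion has depth at most three, so the total running time is polynomial. ∎
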